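\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\CC}{\mathcal C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\ple}{\preccurlyeq}
\newcommand{\ep}{\epsilon}
\newcommand{\til}{\widetilde}
\newcommand{\bfheading}[1]{\par\smallskip\noindent{\bf #1}}
\newcommand{\Restate}[4]{\par\medskip\noindent{\bf #1 \ref{#2}} (#3) {\it #4}\par\medskip}

\begin{document}

\title[Conjugator length and the genus]{Conjugator length in mapping class groups: dependence on the surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
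\tableofcontents

\section{Introduction}\label{intro}

Let $S$ be an orientable surface of genus $g$ with $p$ punctures, and $\Mod(S)$ its mapping class group. Masur and Minsky \cite[Theorem 7.2]{MM2} proved that two conjugate pseudo-Anosov elements $h_1,h_2$ have a conjugator $w$ of word length
\begin{equation}\label{linear}
|w|\le K(|h_1|+|h_2|),
\end{equation}
where $K$ depends on $S$ and the generators. Tao \cite{Tao} extended this to all elements. See \cite{BD,AB} for other proofs and generalizations, and \cite{BRS} for a recent survey.

For a fixed surface the linear order cannot be improved, and what remains is the constant $K$. The known proofs do not make it explicit, which limits their algorithmic use (see Calvez \cite{Cal}), and we know of no earlier estimate of its growth with $S$.

Here we determine the best constant, up to a factor polynomial in $g$ and $p$. It is polynomial for pseudo-Anosov elements and for braids. In general it is not: it grows like the largest order of a permutation of $g$ letters.

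The remainder of this section states the results and describes the example responsible for this growth. Section \ref{defs} collects estimates on intersection and twisting, and Section \ref{words} uses them to prove a distance formula with polynomial constants. Section \ref{pieces} treats pseudo-Anosov and periodic maps. Section \ref{MCG} proves the upper and lower bounds on $K$.

\subsection{The conjugacy problem}
To compare different surfaces we need generators chosen in a uniform way. Take a disk containing a row of $g$ handles followed by $p$ punctures, which we call {\em beads}, and cap it off to obtain $S$. The subsurface $D_i$ made of two consecutive beads has one of three topological types. For each type fix, once and for all, a finite generating set of its mapping class group rel boundary. The copies of these sets in the $D_i$ are the {\em standard generators}, and $|\cdot|$ is their word length. The obvious choices give Lickorish's $3g-1$ twists when $p=0$ and Artin's half-twists when $g=0$.

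We assume $3g-3+p\ge2$ and put $\kappa=2g+p$. Let $K(S)$ be the least constant for which \eqref{linear} can be achieved for all conjugate pairs, and $K_{pA}(S)$ the least constant for pseudo-Anosov pairs. Let $\Lambda(n)$ be {\em Landau's function}, the largest order of a permutation of $n$ letters, with $\Lambda(0)=1$. By theorems of Landau and Nicolas (see \cite{Nic}),
\begin{equation}\label{landau}
\log\Lambda(n)\sim\sqrt{n\log n},\qquad \Lambda(n+1)/\Lambda(n)\to1 .
\end{equation}

\Restate{Theorem}{upper}{Uniform Conjugacy Bound}{There is an absolute constant $C$ such that any conjugate $h_1,h_2\in\Mod(S)$ have a conjugator $w$ with
$$|w|\le \kappa^C\Lambda(g)\,(|h_1|+|h_2|).$$
If $h_1$ is pseudo-Anosov or periodic, the factor $\Lambda(g)$ can be omitted.}

\Restate{Theorem}{lower}{Lower Bounds}{There is an absolute constant $C$ such that $K(S)\ge\Lambda(g)/C$, and $K_{pA}(S)\ge g/C$ when $g\ge4$.}

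Thus for closed surfaces
$$\log K(S)\sim\sqrt{g\log g},\qquad g/C\le K_{pA}(S)\le g^{C}.$$
In large genus the lower bounds are realized by arbitrarily long elements, so they cannot be absorbed in an additive constant. In genus zero the Landau factor disappears:

\Restate{Corollary}{braids}{Braids}{Conjugate braids $h_1,h_2\in B_n$, $n\ge4$, have a conjugator of length at most $n^C(|h_1|+|h_2|)$ in Artin's generators. The conjugacy problem for braids is in NP when $n$, written in unary, is part of the input.}

\subsection{A distance formula}
The formula of \cite[Theorem 6.12]{MM2} estimates word length by a sum over all subsurfaces, with constants obtained by induction on complexity. We keep only the annuli, and replace all other terms by the logarithm of an intersection number. Theorem \ref{distance} says that for a base marking $\mu$ and a polynomial threshold $M$, the length $|w|$ agrees up to polynomial factors with
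$$\log i(\mu,w\mu)+\sum_\gamma\bigl(d_\gamma(\mu,w\mu)-M\bigr)_+ .$$

For a fixed surface, estimates of this kind follow from \cite{MM2} and Rafi \cite{Raf}. Our proof uses Rauzy induction \cite{Rau}, accelerated as in Agol--Hass--Thurston \cite{AHT}. The closest earlier results are those of Dynnikov--Wiest \cite{DW} and Lackenby--Yazdi \cite{LY}, who obtain polynomial bounds when a large power of a twist may be used at little cost. We have to pay for each twist, and so must identify the total amount of twisting.

\subsection{Motivating example}
Let $f$ be a pseudo-Anosov map of a sphere with $g+1$ holes, which permutes the holes by a permutation $\pi$ of order $N$. Glue two copies of the sphere hole to hole, and let $h$ act as $f$ on both. Typically the centralizer of $h$ consists, up to twists, of the pairs $(f^a,f^b)$ with $a\equiv b \bmod N$.

Now glue by $\pi^j$ instead. The new map is about as simple as $h$, since only a permutation has changed, and it is conjugate to $h$ by $(f^j,1)$. But every conjugator has the form $(f^a,f^b)$ with $a-b\equiv j \bmod N$. For $j$ near $N/2$, one of the exponents is at least about $N/4$, and $N$ can be as large as $\Lambda(g+1)$. The proof of Theorem \ref{upper} shows that this is the only source of superpolynomial growth.

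\subsection{Further directions}
We have not optimized the exponent $C$, and the exact polynomial factor in $K(S)$ remains undetermined. Nor do we obtain a polynomial-time algorithm. Bell and Webb have announced one for each fixed surface (see \cite{SW}), and Baroni \cite{Bar} decides the Nielsen--Thurston type in time polynomial in the surface as well. It would be interesting to combine such methods with Corollary \ref{braids}.

\section{Intersection and twisting}\label{defs}

This section sets up the two quantities we will estimate. The facts in it are mostly familiar, but we need to know how their constants depend on the surface.

\subsection{Basic definitions and notation}
The symbols $C$, $C_0$ and $O(1)$ denote absolute constants. We write
$$x\ple y\quad\text{to mean}\quad x\le\kappa^Cy .$$
When $\ple$ appears in a hypothesis, the exponent in the conclusion may depend on the one assumed. Statements are chained together only a bounded number of times, so all exponents are absolute in the end.

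A {\em piece} of a multicurve is a component of its complement, regarded as a punctured surface. Let $Y$ be $S$ or a piece other than a thrice-punctured sphere, with a complete hyperbolic metric of finite area. {\em Curves} are simple, essential and nonperipheral. {\em Arcs} are simple and essential, and join punctures. A {\em system} is a finite set of isotopy classes of curves and arcs, not necessarily disjoint. It {\em fills} if it crosses every curve. Its geodesic representative then cuts $Y$ into disks and once-punctured disks. For systems $A,B$ put
$$I(A,B)=\sum_{\alpha\in A,\ \beta\in B}\bigl(1+i(\alpha,\beta)\bigr),\qquad \rho(A,B)=\log 3I(A,B).$$

\begin{lemma}\label{product}
If $F$ fills then $I(A,B)\le3I(A,F)I(F,B)$. Hence $\rho$ satisfies the triangle inequality on filling systems.
\end{lemma}
\begin{proof}
The system $F$ cuts $\alpha\notin F$ into at most $I(\alpha,F)$ segments, and likewise $\beta\notin F$. Two simple geodesic segments crossing a disk or once-punctured disk meet at most twice. The case where $\alpha$ or $\beta$ is in $F$ is trivial.
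\end{proof}

\subsection{Annular projections}
We use the annular complex $\CC(\gamma)$ of \cite[\S2.4]{MM2}. Its vertices are the arcs crossing the compactified annular cover of the curve $\gamma$. Distinct vertices have distance $1+|x\cdot y|$, where the algebraic intersection number satisfies $x\cdot z=x\cdot y+y\cdot z+O(1)$. A system projects to the set of its lifts that cross the annulus, and $d_\gamma(A,B)$ is the diameter of the union of two projections.

If $\alpha,\beta$ cross $\gamma$, let $\tau_\gamma(\alpha,\beta)=x\cdot y$ for lifts $x,y$ of them. This is defined up to $O(1)$ and is invariant under mapping classes. Applying to $\beta$ a multitwist with exponent $n$ about $\gamma$ changes it by $n+O(1)$, with a suitable sign convention.

Part (2) of the next lemma is Behrstock's inequality \cite{Beh} for annuli. That its constant is absolute was observed by Leininger (see \cite{Man}).

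\begin{lemma}[Three Lifts]\label{three}\mbox{}
\begin{enumerate}
\item If two lines in the universal cover both cross three distinct lifts of $\gamma$, then in the annular cover of the middle lift they have distance $O(1)$.
\item There is $C_0$ such that, if $\alpha$ and $\gamma'$ cross $\gamma$ and $d_\gamma(\alpha,\gamma')\ge C_0$, then $\alpha$ crosses $\gamma'$ and $d_{\gamma'}(\alpha,\gamma)<C_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\zeta$ be the covering translation of the middle lift. Both lines end in the two half-planes cut off by the outer lifts. The $\zeta$-translates of these half-planes are disjoint, so one line misses every nontrivial $\zeta$-translate of the other.

(2) Some lift of $\alpha$ crosses three $\zeta$-translates of a lift of $\gamma'$, and so does the axis of $\zeta$. Apply (1) to $\gamma'$.
\end{proof}

In particular, if $A$ fills and all its projections have diameter at most $b$, then for crossing curves $\gamma,\gamma'$
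\begin{equation}\label{behrstock}
\min\bigl(d_\gamma(A,\gamma'),\,d_{\gamma'}(A,\gamma)\bigr)\le b+C_0 .
\end{equation}

\begin{lemma}[Cutting]\label{cutting}
Let $\Gamma$ be a multicurve and $\alpha,\beta$ curves or arcs not in $\Gamma$. Let $i_Z(\alpha,\beta)$ be the intersection number of their restrictions to a piece $Z$, counted with multiplicity. Let $s$ range over the curves of $\Gamma$ crossed by both.
\begin{enumerate}
\item We have $d_s(\alpha,\beta)\le i(\alpha,\beta)+O(1)$, and
$$i(\alpha,\beta)\le\sum_Zi_Z(\alpha,\beta)+\sum_si(\alpha,s)\,i(\beta,s)\bigl(d_s(\alpha,\beta)+O(1)\bigr).$$
\item If the numbers $\tau_s(\alpha,\beta)$ have the same sign and exceed $C$ in absolute value, then twisting $\alpha$ once about each curve of $\Gamma$, in the direction determined by this sign, lowers $i(\alpha,\beta)$ by at least $\sum_si(\alpha,s)\,i(\beta,s)$.
\end{enumerate}
\end{lemma}
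\begin{proof}
Thicken $\Gamma$ to annuli and put everything in minimal position. Whenever a complementary region is a triangle with sides on $\alpha$, $\beta$ and an annulus, push its apex into the annulus. When no such triangle remains, the intersections in each piece are minimal, by the bigon criterion for arcs \cite[\S1.2]{FM}.

Consider a strip covering an annulus, with translation $\zeta$, and lifts $\til\alpha,\til\beta$ crossing it. If they meet outside the strip, they cut off a triangle based on it. Another strip must cross this triangle, since otherwise an innermost subtriangle could still be pushed. So $\til\alpha$ and $\til\beta$ enter the same next strip. On each side this happens for at most one of the lines $\zeta^n\til\beta$.

Hence, within the annulus about $s$, each strand of $\alpha$ crosses each strand of $\beta$ with total sign $\tau_s(\alpha,\beta)+O(1)$, and without cancellation. Both parts follow.
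\end{proof}

\subsection{Chains}
For filling systems and a threshold $M$, define
$$\Delta_M(A,B)=\rho(A,B)+\sum_\gamma\bigl(d_\gamma(A,B)-M\bigr)_+ ,$$
where $x_+=\max(x,0)$ and the sum is over all curves. Then
$$\Delta_{M+M'}(A,B)\le\Delta_M(A,F)+\Delta_{M'}(F,B).$$
We write $\Delta(A,B)\ple L$ if $\Delta_M(A,B)\ple L$ for some $M\ple1$.

A {\em chain} of length $m\ge1$ is a sequence of filling systems $A_0,\dots,A_m$ with $I(A_j,A_{j+1})\ple1$. The next proof follows the count in \cite[Theorem 6.10]{MM2}.

\begin{lemma}[Chains]\label{chains}
For a chain of length $m$ we have $\Delta(A_0,A_m)\ple m$, with threshold independent of $m$.
\end{lemma}
\begin{proof}
The bound on $\rho$ is Lemma \ref{product}. By Lemmas \ref{product} and \ref{cutting} there is $b\ple1$ bounding every $d_\gamma(A_j,A_{j+1})$. Put $E=2(b+C_0)$. Call $\gamma$ {\em active} at $j$ if $A_0,A_j,A_m$ are pairwise more than $E$ apart in $\CC(\gamma)$. A curve is active for at least $(d_\gamma(A_0,A_m)-2E-b)/b$ values of $j$.

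Two crossing curves $\gamma,\gamma'$ are never active at the same $j$. Indeed, two of the three systems satisfy the same alternative in \eqref{behrstock}, and so are within $E$ in $\CC(\gamma)$ or in $\CC(\gamma')$. Thus at most $2\kappa$ curves are active at each $j$, and the lemma holds with $M=2E+b$.
\end{proof}

If $A$ is a filling system of curves in $S$, let $A|_Y$ be the set of classes of its components in the piece $Y$. It fills $Y$, and each curve of $A$ contributes at most $3\kappa$ classes. Restriction does not increase intersection numbers. For $\gamma\subset Y$ it changes $d_\gamma$ by $O(1)$, since two lifts can cross outside the lift of $Y$ only if they leave it through the same boundary line. Therefore
\begin{equation}\label{restrict}
\Delta(A,B)\ple L\quad\Longrightarrow\quad\Delta(A|_Y,B|_Y)\ple L .
\end{equation}

\subsection{Graphs}
A connected graph in $Y$ {\em fills} if it carries $\pi_1(Y)$. Vertices of valence two are ignored when counting edges.

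\begin{lemma}\label{carry}
A filling graph with $n$ edges {\em carries} a filling system: one consisting of at most $n^2$ curves, each homotopic to a loop using every edge at most four times.
\end{lemma}
\begin{proof}
Collapse a maximal tree, obtaining simple loops $x_i$. For $i<j$, one of $x_ix_j^{\pm1}$ is simple. Take the essential nonperipheral curves among these and the $x_i$. If all of them missed $\gamma$, then in the tree dual to $\gamma$ the $x_i$ would have pairwise intersecting fixed sets. They would then have a common fixed point, which is impossible.
\end{proof}

If the union of two filling graphs has $\ple1$ edges, then systems $A,B$ carried by them satisfy $I(A,B)\ple1$.

Matou\v sek, Sedgwick, Tancer and Wagner \cite[Theorem 1.2]{MSTW} proved the following. Given two families, each of at most $N$ disjoint curves and proper arcs in a compact surface, some homeomorphism fixing the boundary pointwise moves one to cross the other $O(N^4)$ times. Deleting neighborhoods of vertices, of punctures, and of an auxiliary graph $H$, we obtain:

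\begin{lemma}[Untangling]\label{untangle}
Let $G,G'$ be graphs transverse to a possibly empty graph $H$, such that $G\cup H$ and $G'\cup H$ have at most $N$ edges. There is an orientation-preserving homeomorphism $u$, fixing $H$, the boundary and the punctures, such that $G$ and $uG'$ cross $O(N^4)$ times.
\end{lemma}

\section{Word length estimates}\label{words}

The aim of this section is Theorem \ref{distance}. Let $\mathbf m=\{m_1,\dots,m_g\}$ be the meridians of the handles. Let $\mu$ be the union of $\mathbf m$ with a filling system carried by the standard rose for $\pi_1(S)$. Then $I(\mu,\mu)\ple1$, and $I(\mu,u\mu)\ple1$ for every standard generator $u$.

\subsection{Mapping classes of small complexity}
We need a converse. Its second step is a quantitative form of the argument of Hatcher and Thurston \cite{HT}; compare \cite{LY}.

\begin{proposition}\label{small}
If $I(\mu,u\mu)\ple1$ then $|u|\ple1$.
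\end{proposition}
\begin{proof}
{\em Step 1: $u$ preserves $\mathbf m$.} Cutting along $\mathbf m$ gives a sphere with a row of $\kappa$ punctures, on which $u$ induces a map $\bar u$. By Lemma \ref{product}, the $\bar u$-images of the standard arcs cross the standard arcs $\ple1$ times. After composing with $\sigma_i\cdots\sigma_{\kappa-1}$ or its inverse, the last puncture is fixed. The map is then given by a braid that takes the free generators of the fundamental group to words of total length $\ple1$.

For a nontrivial braid, some Artin generator or its inverse shortens this total length \cite[proof of Theorem 1.9]{Bir}. So $\bar u$ is a braid word of length $\ple1$. We make it pure by multiplying $u$ by $\ple1$ elements, each of which exchanges adjacent beads of the same kind or turns a handle around. Each of these has bounded length, both in $S$ and as a braid.

A pure braid becomes trivial when its crossings are changed so that strand $i$ always lies over strand $j$ for $i<j$. Hence our braid is a product of $\ple1$ conjugates of elements $\sigma_k^{\pm2}$ by such layered braids. In a layered braid each point can be kept at its own height. Each factor is therefore the full twist along an arc that is monotone in height. It pushes one endpoint along the arc, around the other endpoint, and back. So it is a product of at most $2\kappa+1$ of the usual pure braid generators $A_{ij}^{\pm1}$.

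Each $A_{ij}$ lifts to a Dehn twist in $S$. At most $\kappa$ exchanges of beads conjugate it to one of a fixed finite list of twists in some $D_l$. We conclude that $uv$ is a multitwist about $\mathbf m$ for some $v$ with $|v|\ple1$. Its exponents are bounded by $d_{m_i}(\mu,u\mu)+d_{m_i}(u\mu,uv\mu)+O(1)\ple1$, so $|u|\ple1$.

{\em Step 2: the general case.} Let $\bar S$ be $S$ with the punctures filled in. A {\em cut system} is a set of $g$ disjoint curves in $S$ that are independent in $H_1(\bar S;\Z/2)$. Let $G=\mu\cup u\mu$, a filling graph with $\ple1$ edges.

Given an ordering of the edges, let $F_0\subset F_1\subset\cdots$ be thin neighborhoods of the vertices together with the first $k$ edges. The curves $\bigcup_k\partial F_k$ cross $G$ only $\ple1$ times. They cut $\bar S$ into planar parts, so they contain a cut system. Any two cut systems among them are related by at most $g$ exchanges of one curve.

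Transposing the $k$th and $(k+1)$st edges changes only $\partial F_k$, and the new version crosses the old at most four times. Since $F_{k+1}\setminus F_{k-1}$ has genus at most one, the unchanged curves include $g-1$ independent ones. Some ordering yields $\mathbf m$ and another yields $u\mathbf m$. So these are joined by $\ple1$ cut systems, each crossing $G$ only $\ple1$ times, in which each step replaces a curve $c$ by a curve $c'$ crossing it at most four times.

Cut $\bar S$ along the other $g-1$ curves and cap off, obtaining a torus. The pair $c,c'$ has finitely many possible configurations there. So we can interpolate boundedly many curves with boundedly many crossings, consecutive ones crossing exactly once. We keep them away from the caps and punctures. By Lemma \ref{untangle}, with $H$ the union of the two cut systems, we may assume that they too cross $G$ only $\ple1$ times.

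We now have cut systems $\mathbf m=\mathbf m_0,\dots,\mathbf m_n=u\mathbf m$, with $n\ple1$, in which each new curve crosses the one it replaces once. Let $a_1$ be the longitude of the first handle, and let $v$ be an element of bounded length in that handle exchanging $m_1$ and $a_1$. By change of coordinates there are $u_k$ with $u_k\mathbf m=\mathbf m_k$ and $u_kv\mathbf m=\mathbf m_{k+1}$. By Lemma \ref{untangle}, with $H=\mathbf m_k\cup\mathbf m_{k+1}$, we may take $I(\mu,u_k\mu)\ple1$. Step 1 applies to $u_0$, to each $(u_kv)^{-1}u_{k+1}$, and to $(u_{n-1}v)^{-1}u$. This bounds $|u|$.
\end{proof}

\subsection{The distance formula}

\begin{theorem}[Polynomial Distance Formula]\label{distance}
There is $M_0\ple1$ such that for all $w\in\Mod(S)$ and $M\ge M_0$,
$$\Delta_M(\mu,w\mu)\ple|w|+1\qquad\text{and}\qquad|w|\ple M\,\Delta_M(\mu,w\mu).$$
\end{theorem}
\begin{proof}
A word gives a chain, so the first inequality is Lemma \ref{chains}. For the second, put $\nu=w\mu$. By Lemma \ref{untangle}, each member $A_j$ of a chain of curve systems satisfies $I(A_j,u_j\mu)\ple1$ for some $u_j$. Proposition \ref{small} then gives $|u_j^{-1}u_{j+1}|\ple1$. So it suffices to find a chain from $\mu$ to $\nu$ of length $\ple M\Delta_M(\mu,\nu)$.

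\bfheading{Bands.} Realize $\mu$ and $\nu$ as graphs in general position, with the curves pairwise in minimal position. Let $J$ be the union of intervals obtained from $\mu$ by deleting small neighborhoods of its vertices. We will shrink $J$ step by step, discarding intervals that miss $\nu$.

At each stage, cut $\nu$ at its vertices and at $J$ into {\em strands}. A {\em band} is a sequence of strands in which consecutive ones are opposite sides of an unpunctured complementary rectangle, whose other sides lie in $J$. Its {\em width} is the number of strands. Its {\em height} is the number of points of $\mu$ on a strand, with endpoints counted as $\frac12$. An Euler characteristic count in each face of $\mu$ shows that initially the strands can be partitioned into $n\ple1$ bands.

Take an interval of $J$ and look at its right end. The last crossing belongs to a band $a$ on one side and a band $b$ on the other. These are distinct, since otherwise orientability would make a strand close up to a curve of $\nu$ with no vertices. Suppose their widths satisfy $x_a\ge x_b$. A {\em step} deletes the part of the interval containing the last $x_b$ crossings. This prolongs $b$ along $a$, increasing its height, and reduces the width of $a$ to $x_a-x_b$. If $x_a>x_b$ we say that $a$ {\em wins}. If $x_a=x_b$ the step is a {\em tie} and $a$ disappears, so there are at most $n$ ties. We work on one interval until it is exhausted, which happens at a tie, and then pass to the next.

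At each stage $J$, the vertices of $\nu$, and one strand from each band form a filling graph. The union of two successive graphs has $\ple1$ edges, as does the union of the first with $\mu$. The last graph is $\nu$. By Lemma \ref{carry} we get a chain, and it remains to count the steps.

\bfheading{The number of runs.} A {\em run} is a maximal sequence of consecutive steps won by the same band. If one run follows another with no tie between, the old winner loses the first step of the new run. So either the new run at least halves the width of its winner, or that winner ends up wider than the previous winner did. Widths never increase, so among any $n+1$ such consecutive runs one halves a width. The initial widths are at most $I(\mu,\nu)$. Hence the number of runs is $\ple\rho(\mu,\nu)$.

\bfheading{The length of a run.} Let $a$ be the winner. Each step moves the losing band end to the other end of $a$. Unless that other end lies on the opposite side of the same interval, the run has at most $2n$ steps, and we put $d=0$. If it does lie there, the band ends to its right are permuted cyclically. Let $y$ be their total width and $d$ the number of complete cycles. In either case the run has at most $2n(d+1)$ steps.

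Suppose $d\ge2$. At the start of the run $x_a>dy$, and passing through $a$ shifts a crossing $y$ places to the left. So some $\beta\in\nu$ passes through $a$ at least $d$ times in succession. Let $\gamma$ be the simple loop made of a strand of $a$ and a segment of $J$, and $\zeta$ the corresponding covering translation. For each curve of $\mu$, a lift $\til\beta$ traces a geodesic in the dual tree, which is $\zeta$-periodic for $d\ge 2$ periods. It follows that $i(\gamma,\mu)$ equals the height of $a$. In particular $\gamma$ is a curve.

Let $\alpha\in\mu$ contain the interval. Then $\til\beta$ crosses $d+1$ lifts $\zeta^i\til\alpha$, all of which cross the axis of $\zeta$. The line $\til\beta$ is not $\zeta$-invariant, because of the shift by $y$. Its endpoints are not on the same side of the axis, or it would cross $\zeta\til\beta$. So $\til\beta$ crosses the axis, and $d_\gamma(\mu,\nu)\ge d$.

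The height of a band increases between any two runs that it wins. So each $\gamma$ arises from at most $n$ runs. The total number of steps is therefore at most
$$n+2n(M+1)\cdot\#\{\text{runs}\}+2n^2\sum_\gamma\bigl(d_\gamma(\mu,\nu)-M\bigr)_+ ,$$
which is $\ple M\Delta_M(\mu,\nu)$.
\end{proof}

\section{Pseudo-Anosov and periodic maps}\label{pieces}

We now show that two systems which are moved little by $f\in\Mod(Y)$ can be brought close together by an element commuting with $f$. Throughout this section $L\ge1$, and $A,B$ are filling systems in $Y$ with $I(A,A),I(B,B)\ple1$. We assume, with a single threshold, that
\begin{equation}\label{hyp}
\Delta(A,f^kA),\ \Delta(B,f^kB)\ple|k|L\qquad(k\ne0).
\end{equation}
Fix $Q\ple1$, large enough for the arguments below, and put $E_\gamma(A)=\max_{|k|\le Q}d_\gamma(A,f^kA)$. For some $M\ple1$ we have
\begin{equation}\label{error}
\sum_\gamma\bigl(E_\gamma(A)-M\bigr)_+\ple L,
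\end{equation}
and similarly for $B$.

\subsection{Flat geometry}
Let $f$ be pseudo-Anosov with dilatation $\lambda$. Penner \cite{Pen} proved that $\log\lambda\ge1/(C\kappa)$. Since $I(A,f^kA)$ grows like $\lambda^k$, we also have $\log\lambda\ple L$.

Consider the unit-area flat metrics along the Teichm\"uller axis of $f$. In each, $f$ multiplies horizontal lengths by $\lambda$ and vertical lengths by $1/\lambda$. Let $\Sigma$ be the set of singularities and punctures, of which there are $O(\kappa)$. No saddle connection is horizontal or vertical. So each is {\em balanced}, meaning that it has slope $\pm1$, at exactly one point of the axis.

We use the following standard facts (see \cite[\S3.1]{MM2} and \cite[\S2]{MT}). Every curve or arc has a geodesic representative, possibly passing through punctures, which is a concatenation of saddle connections and a limit of simple representatives. If lifts of two such geodesics, or of one of them and a nonsingular leaf, cross transversely at a regular point, then they do so only once, and the corresponding hyperbolic lines cross. So the transverse crossings of $\alpha$ and $\beta$, counted with multiplicity, number at most $i(\alpha,\beta)$. Conversely, $i(\alpha,\beta)$ exceeds this count by at most two for each pair of visits to $\Sigma$.

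\begin{lemma}[Density]\label{density}
There is $r=O(\kappa)$ such that the following hold in every metric on the axis, with $\ep=1/((r+1)\lambda^r)$.
\begin{enumerate}
\item At most $r$ saddle connections are pairwise disjoint, and every saddle connection has length at least $\ep$.
\item Let $c$ be a saddle connection and $F=c\cup fc\cup\dots\cup f^rc$. A straight segment that misses $F$ and makes an angle at least $\theta$ with each $f^kc$, $0\le k\le r$, has length at most $C/(\ep\theta^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion is an Euler characteristic count. The subsurfaces of $Y\setminus\Sigma$ filled by $c,\dots,f^kc$ increase with $k$, and can do so strictly only $O(\kappa)$ times. Once two successive ones agree they are $f$-invariant, hence the whole surface. So for suitable $r$, every face of $F$ is a disk containing at most one point of $\Sigma$.

Such a disk has area at most $(\text{perimeter})^2/2\pi$. This is the isoperimetric inequality in nonpositive curvature, applied to a double cover if there is a cone angle $\pi$. So $F$ has length at least 1, which gives $|c|\ge\ep$.

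For (2), the $\ep/2$-neighborhoods of the points of $\Sigma$ are disjoint cones. So every subsegment of length $\ep$ contains a point at least $\ep/4$ from $\Sigma$. If the segment has length $l$, choose at least $l/2\ep-2$ such points, at distance at least $\ep$ along the segment from each other and from its ends.

The disk of radius $(\ep/8)\sin\theta$ about such a point misses $F$, since a saddle connection of $F$ entering it would continue straight and hit the segment. So these disks lie in a single face. A flat coordinate on that face is defined up to sign, so the disks cover each point at most twice. Their total area is then at most 2, and (2) follows.
\end{proof}

\begin{proposition}[Pseudo-Anosov Alignment]\label{pA}
If $f$ is pseudo-Anosov then $\Delta(A,f^jB)\ple L$ for some $j$.
\end{proposition}
\begin{proof}
Choose saddle connections $c_A$ and $c_B$ in the geodesics of some $\alpha\in A$ and $\beta\in B$. Work in the metric where $c_A$ is balanced. Replacing $B$ by some $f^jB$, we may assume that $c_B$ is balanced within distance $\log\lambda$ along the axis.

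\bfheading{Intersections.} Let $c$ be a saddle connection occurring $m$ times in an element of $A$. It crosses $f^kc$ for some $1\le k\le r$, so $m^2\le I(A,f^kA)$.

If $c$ has slope at least 1 in absolute value, it makes an angle at least $1/(C\kappa)$ with each of $fc_A,\dots,f^{r+1}c_A$. It crosses these at most $\sum_{k=1}^{r+1}I(A,f^kA)$ times. By Lemma \ref{density}, $\log|c|\ple L$. If the slope is smaller, use negative powers of $f$.

Each element of $A$ contains at most $r$ distinct saddle connections, so the logarithm of its length is $\ple L$. The same holds for $B$, since changing the metric costs a factor of at most $\lambda$. Two straight segments of length $\ep/10$ cross at most twice, and $\log(1/\ep)\ple L$. Hence $\rho(A,B)\ple L$.

\bfheading{Twisting.} Let $\gamma$ be any curve, and $c$ a saddle connection in its geodesic. Suppose $c$ has slope at most 1 in absolute value. Otherwise exchange horizontal with vertical, and $f$ with $f^{-1}$. Let $\mathcal V$ be the vertical foliation.

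In the metric where it is balanced, each of $c_A,c_B$ contains a diagonal of a square of side $\ep/4$ free of singularities. So $f^{-q}c_A$ contains a diagonal of an immersed rectangle, free of singularities, with height at least $\lambda^{q-1}\ep/4$ and width at most $\lambda^{1-q}\ep/4$. By Penner's bound we can choose $q\ple1$ so that the height exceeds any prescribed absolute multiple of $r/\ep$.

Take a nonsingular vertical leaf through the rectangle. By Lemma \ref{density}, with $\theta=\pi/4$, the middle half of its passage crosses $c\cup\dots\cup f^rc$ at least $2r+3$ times. So it crosses some $f^kc$ three times. Each of these crossings continues across the rectangle and meets the diagonal. Thus the leaf and a lift of $f^{-q}\alpha$ cross three common lifts of $f^k\gamma$. By Lemma \ref{three} and the invariance of $\mathcal V$,
$$d_\gamma(f^{-q-k}\alpha,\mathcal V)=O(1).$$
The same holds for $\beta$, perhaps with another $k$. So $d_\gamma(A,B)\le E_\gamma(A)+E_\gamma(B)+O(1)$, and \eqref{error} finishes the proof.
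\end{proof}

\subsection{Periodic maps}
We begin with a bound for actions on homology.

\begin{lemma}\label{homology}
Let $O$ be a compact surface with nonempty boundary and $|\chi(O)|\ple1$. Let $P$ contain one point of each boundary component, let $R$ be a standard rose in $O$, and let $1\le m\ple1$. Every element of $\Mod(O,\partial O)$ acts on $H_1(O,P;\Z/m)$ as a product of $\ple1$ Dehn twists, about curves that cross $R$ only $\ple1$ times.
\end{lemma}
\begin{proof}
Glue a connected planar surface to $O$ along the whole boundary. This identifies $H_1(O,P)$ with the first homology of a closed surface. Take a symplectic basis $a_i,b_i,d_j,e_j$, where $a_i,b_i$ are standard curves in $O$ and the $d_j$ are all but one of its boundary curves. Our mapping class fixes the $d_j$.

For distinct $v,v'\in\{a_i,b_i,d_j\}$ with $\langle v,v'\rangle=0$, one of $v\pm v'$ is represented by a standard band sum. The twists about these three curves generate the maps
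$$x\mapsto x+t\langle x,v\rangle v,\qquad x\mapsto x+t\bigl(\langle x,v\rangle v'+\langle x,v'\rangle v\bigr),$$
and modulo $m$ each takes at most $3m$ twists.

Those with $v,v'\in\{a_i,b_i\}$ are the elementary symplectic matrices. By Gaussian elimination, using Euclid's algorithm, $\ple1$ of them make the action trivial on $\langle a_i,b_i,d_j\rangle/\langle d_j\rangle$. Those with $v\in\{a_i,b_i\}$ and $v'=d_j$ then make it fix all $a_i$ and $b_i$. What remains is $e_j\mapsto e_j+\sum_ls_{jl}d_l$ with $(s_{jl})$ symmetric, and this is removed using $v,v'\in\{d_j\}$.
\end{proof}

In the next proof, the idea that finite order is incompatible with the ordering of large projections is due to Tao \cite{Tao}.

\begin{proposition}[Periodic Alignment]\label{periodic}
If $f$ has finite order then $\Delta(A,zB)\ple L$ for some $z\in\Mod(Y)$ which commutes with $f$ and fixes every puncture.
\end{proposition}
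\begin{proof}
Realize $f$ as an isometry. Its order is $m=O(\kappa)$. Remove small invariant neighborhoods of the punctures, of the points with nontrivial stabilizer, and of one further orbit. What remains is a cyclic cover of a compact surface $O$ as in Lemma \ref{homology}.

For $u\in\Mod(O,\partial O)$ the preimage of $uR$ is a filling graph. Let $X(u)$ be the $f$-orbit of a filling system that it carries. Then $I(X(u),X(u))\le b_0$ for some $b_0\ple1$. The geodesics of any $f$-invariant system $X$ project to a graph in $O$, so Lemma \ref{untangle} gives $u$ with
\begin{equation}\label{quotient}
I(X(u),X)\ple I(X,X)^4 .
\end{equation}

\bfheading{An invariant system near $A$.} Let $\hat A=\bigcup_kf^kA$. Among invariant filling systems of curves with $I(A^*,A^*)\le b_0$, choose $A^*$ minimizing $I(A^*,\hat A)$. By \eqref{quotient}, $\rho(A^*,A)\ple L$. We claim that for a suitable $b\ple1$ and every $\gamma$,
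\begin{equation}\label{hull}
d_\gamma(A^*,\hat A)\le\diam_\gamma(\hat A)+b .
\end{equation}
If not, then all twisting numbers about $\gamma$ between $A^*$ and $\hat A$ are large and of one sign. By invariance the same holds about every $f^k\gamma$. If these curves form a multicurve, twisting $A^*$ about all of them preserves invariance and lowers $I(A^*,\hat A)$, by Lemma \ref{cutting}(2). This contradicts the choice of $A^*$.

Otherwise $\gamma$ crosses $f^k\gamma$ for some $k$. Put $\gamma_i=f^{ki}\gamma$. The systems $A^*$ and $A$ are far apart in both $\CC(\gamma_0)$ and $\CC(\gamma_1)$, so they satisfy opposite alternatives in \eqref{behrstock}. Thus in one of these two complexes $A^*$ is near the other curve, and in the other complex it is far from the other curve. Since $A^*$ is invariant, it follows for large $b$ that $d_{\gamma_i}(\gamma_{i-1},\gamma_{i+1})\ge2C_0$ for all $i$.

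By Lemma \ref{three}(2) and induction, $\gamma_0$ crosses $\gamma_i$ and $d_{\gamma_i}(\gamma_0,\gamma_{i-1})<C_0$ for every $i\ge1$. This is absurd for $i=m$, so \eqref{hull} holds. As $\diam_\gamma(\hat A)\le2E_\gamma(A)$, we get $\Delta(A,A^*)\ple L$. Construct $B^*$ in the same way.

\bfheading{Matching the invariant systems.} By \eqref{quotient} there are $u,v$ with $I(X(u),A^*)\ple1$ and $I(X(v),B^*)\ple1$. Let $t=t_1\cdots t_n$, with $n\ple1$, be the product of twists given by Lemma \ref{homology} for $u^{-1}v$.

Then $utv^{-1}$ acts trivially on $H_1(O,P;\Z/m)$. So it lifts to a map $z$ which commutes with $f$ and fixes the fiber over one point of $P$. A path between points of $P$ is homologous mod $m$ to its image, so $z$ fixes the fibers over all of $P$. Hence $z$ extends to $Y$ and fixes every puncture. Finally
$$A^*,\ X(u),\ X(ut_1),\ \dots,\ X(ut),\ zX(v),\ zB^*$$
is a chain, since $X(ut)$ and $zX(v)$ are carried by the same graph. By Lemma \ref{chains}, $\Delta(A^*,zB^*)\ple1$, and the triangle inequality completes the proof.
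\end{proof}

\section{Conjugacy bounds}\label{MCG}

In this section we assemble the pieces to prove Theorem \ref{upper}, and then construct the examples for Theorem \ref{lower}.

Let $h\in\Mod(S)$, and let $\Gamma$ be its canonical reduction system \cite{BLM}. The first return of $h$ to each piece is periodic or pseudo-Anosov. If both sides of $s\in\Gamma$ are periodic, then a power of $h$ that is trivial on both sides twists nontrivially about $s$. From now on $E_\gamma$ is defined in $S$, with $h$ in place of $f$.

\subsection{The reduction system}
We first locate $\Gamma$. For a fixed surface, related bounds appear in \cite{Tao} and \cite{Bel}. Call the lifts of $\Gamma$ to the universal cover {\em walls}. A {\em passage} is a triple of walls crossed consecutively by a lift of some curve. A line {\em makes} the passage if it crosses all three.

\begin{lemma}\label{passage}
For each passage $x$ there are $1\le k\ple1$ and a lift $H$ of $h^k$ such that every line making $x$ is crossed, between the outer walls of $x$, by every line making $Hx$.
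\end{lemma}
\begin{proof}
Suppose a piece adjacent to the middle wall has pseudo-Anosov first return $f$. The passage determines an arc in this piece. Its iterates are distinct, and at most $3\kappa$ arcs are pairwise disjoint. So it crosses its image under $f^j$ for some $1\le j\le3\kappa$. Take the lift exhibiting this crossing.

Otherwise there is $k\ple1$ such that $h^k$ is trivial on both sides, and twists $n$ times about the middle curve with $|n|\ge2$. Let $\zeta$ translate along the middle wall. Some lift $H$ moves one outer wall by $\zeta^{-1}$ and the other by $\zeta^{|n|-1}$, after possibly inverting $\zeta$. The outer walls of $x$ then link those of $Hx$.
\end{proof}

\begin{proposition}[Short Reduction]\label{reduction}
Let $\nu$ be a translate of $\mu$ with $\Delta(\nu,h^k\nu)\ple|k|L$ for $k\ne0$. Then $\log I(\nu,\Gamma)\ple L$ if $\Gamma\neq\emptyset$, and there is $b\ple1$ such that
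$$d_\gamma(\nu,\Gamma)\le E_\gamma(\nu)+b\qquad\text{for every $\gamma$ crossing $\Gamma$.}$$
\end{proposition}
\begin{proof}
Let $\alpha\in\nu$. Each point of $\alpha\cap\Gamma$ determines a passage. By Lemma \ref{passage}, one of the two adjacent arcs of $\alpha\setminus\Gamma$ meets $h^k\alpha$ for some $1\le k\le Q$. So $i(\alpha,\Gamma)\le2\sum_{k=1}^Qi(\alpha,h^k\alpha)$, which gives the first statement.

Let $x$ be a passage made by a lift of $\gamma$, let $\zeta$ be the translation along this lift, and take $k,H$ from Lemma \ref{passage}. Suppose that $d_\gamma(\nu,\Gamma)$ and $d_{h^k\gamma}(\nu,\Gamma)$ both exceed $b$.

Then a lift of some $\alpha\in\nu$ crosses at least $b'$ consecutive $\zeta$-translates of the middle wall of $x$, where $b'=b-\diam_\gamma(\nu)-O(1)$. Its path in the tree dual to $\Gamma$ follows the axis of $\zeta$ between them. So it makes $\zeta^ix$ for at least $b'-2$ values of $i$. These correspond to distinct points of $\alpha\cap\Gamma$, since passages have trivial stabilizers and $\alpha\ne\gamma$.

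Similarly a lift of some $\alpha'\in\nu$ makes $Hx$. By Lemma \ref{passage}, $\alpha'$ crosses $\alpha$ within each of the passages just found. Thus $b'-2\le2I(\nu,\nu)$, which is false for a suitable $b\ple1$. So $\Gamma$ is within $b$ of $\nu$ or of $h^{-k}\nu$ in $\CC(\gamma)$.
\end{proof}

The next lemma lets us build elements of the centralizer one piece at a time.

\begin{lemma}\label{lift}
Suppose $z$ takes each curve of $\Gamma$ to a curve in the same $h$-orbit, and commutes with $h$ as a mapping class of $S\setminus\Gamma$. Then $t'z$ commutes with $h$ for some multitwist $t'$ about $\Gamma$.
\end{lemma}
\begin{proof}
We have $zhz^{-1}=th$ for a multitwist $t$. For $s\in\Gamma$ let $\rot_s(h)=\lim\tau_s(\mu,h^n\mu)/n$, where $n$ runs over multiples of the order of $h$ on $\Gamma$. The limit exists because $\tau_s$ is additive up to bounded error.

It satisfies $\rot_{us}(uhu^{-1})=\rot_s(h)$. Hence it is constant on $h$-orbits, and $\rot_s(th)=\rot_s(h)$. On the other hand, $\rot_s(th)-\rot_s(h)$ is the average exponent of $t$ on the orbit of $s$. So the exponents of $t$ sum to zero on each orbit. This means that $t=ht'h^{-1}t'^{-1}$ for a multitwist $t'$, as required.
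\end{proof}

\subsection{The upper bound}

\begin{theorem}[Uniform Conjugacy Bound]\label{upper}
Any conjugate $h_1,h_2\in\Mod(S)$ have a conjugator $w$ with $|w|\ple\Lambda(g)(|h_1|+|h_2|)$. If $h_1$ is pseudo-Anosov or periodic, the factor $\Lambda(g)$ can be omitted.
\end{theorem}
\begin{proof}
Let $h=h_1$, $h_2=w_0^{-1}hw_0$, $\nu=w_0\mu$ and $L=|h_1|+|h_2|$, which we may assume is positive. By Theorem \ref{distance}, with a single threshold,
\begin{equation}\label{displacement}
\Delta(\mu,h^k\mu),\ \Delta(\nu,h^k\nu)\ple|k|L\qquad(k\ne0).
\end{equation}
We are free to replace $w_0$ by $zw_0$, and $\nu$ by $z\nu$, for any $z$ commuting with $h$. This does not affect \eqref{displacement}. By Theorem \ref{distance} it suffices to arrange that $\Delta(\mu,\nu)\ple\Lambda(g)L$. If $h$ is pseudo-Anosov or periodic, Propositions \ref{pA} and \ref{periodic} give $\Delta(\mu,\nu)\ple L$ directly.

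\bfheading{Ordering the pieces.} For a piece $Y$, at most one component of $S\setminus Y$ has at least half the hyperbolic area of $S$. Call it $Y^+$, taking $Y^+=\emptyset$ if there is none, and let $Y^-=S\setminus Y^+$. Both are connected, so they meet along at most $g+1$ curves.

If $Z\ne Y$ is a piece in $Y^-$, it lies in a component $W$ of $S\setminus Y$ with less than half the area. Then $S\setminus W\subset Z^+$, so $Z^-$ has smaller area than $Y^-$. We treat the $h$-orbits of pieces in order of decreasing area of $Y^-$. For each orbit we will arrange that
\begin{equation}\label{piecebound}
\Delta(\mu|_Y,\nu|_Y)\ple\Lambda(g)L,
\end{equation}
without changing the restriction of $\nu$ to earlier orbits. Thrice-punctured spheres are skipped. They contain no curves, and the restrictions to them always have $I\ple1$.

\bfheading{Aligning an orbit.} Let $Y$ have period $l$, and put $f=h^l|_Y$, $A=\mu|_Y$, $B=\nu|_Y$. These satisfy \eqref{hyp}, by \eqref{restrict}.

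If $f$ is periodic, take $z$ from Proposition \ref{periodic}. Extend it by $h^izh^{-i}$ on $h^iY$ and by the identity on the other pieces. Since $z$ fixes all punctures, this is induced by a mapping class of $S$. Lemma \ref{lift} makes it commute with $h$, and we obtain \eqref{piecebound} for $Y$.

If $f$ is pseudo-Anosov, let $N$ be the order of the permutation by which $h^l$ acts on the boundary curves of $Y^+$. By \eqref{landau}, $N\le\Lambda(g+1)\le C\Lambda(g)$. Let $z$ act as $h^{lN}$ on the pieces in $\bigcup_ih^iY^-$ and as the identity on the rest. The frontier of this union is fixed curve by curve by $h^{lN}$, so $z$ is induced by a mapping class of $S$. By Lemma \ref{lift} we may take it to commute with $h$. It is trivial on the earlier orbits.

Take $j$ from Proposition \ref{pA}, and write $j=Nj'+j''$ with $0\le j''<N$. Apply $z^{j'}$ to $\nu$. This replaces $B$ by $f^{Nj'}B$, and \eqref{hyp} gives $\Delta(f^jB,f^{Nj'}B)\ple NL$. So again \eqref{piecebound} holds for $Y$.

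In both cases it follows for the pieces $h^iY$ by \eqref{displacement} and the triangle inequality.

\bfheading{Reassembling the surface.} The product of the twists about an $h$-orbit in $\Gamma$ commutes with $h$. Using powers of these products, we arrange that $d_s(\mu,\nu)\ple1$ for one curve $s$ in each orbit. Then for some $b\ple1$,
$$d_\gamma(\mu,\nu)\le E_\gamma(\mu)+E_\gamma(\nu)+b$$
for all $\gamma\in\Gamma$. By Proposition \ref{reduction} this also holds for all $\gamma$ crossing $\Gamma$. Every other curve lies in a piece. So \eqref{error} and \eqref{piecebound} bound the twisting sum in $\Delta(\mu,\nu)$ by $\ple\Lambda(g)L$.

Finally apply Lemma \ref{cutting}(1). The multiplicities of arcs and the numbers $i(\alpha,s)$, $i(\beta,s)$ are bounded by Proposition \ref{reduction}. The intersections within pieces are bounded by \eqref{piecebound}, and $d_s(\mu,\nu)\ple L$. Taking logarithms gives $\rho(\mu,\nu)\ple\Lambda(g)L$.
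\end{proof}

\begin{corollary}[Braids]\label{braids}
Conjugate braids $h_1,h_2\in B_n$, $n\ge4$, have a conjugator of length at most $n^C(|h_1|+|h_2|)$. The conjugacy problem for braids is in NP when $n$, written in unary, is part of the input.
\end{corollary}
\begin{proof}
The quotient of $B_n$ by its center is the stabilizer of the last puncture in $\Mod(S_{0,n+1})$. Each centralizing element used above keeps every puncture in its $h$-orbit. So if $w_0$ lies in this stabilizer, then so does $w$.

Rewrite $w$ using the coset representatives $\sigma_i\cdots\sigma_n$. Each letter becomes trivial, some $\sigma_j^{\pm1}$ with $j<n$, or a conjugate of $\sigma_n^{\pm2}$ by $\sigma_i\cdots\sigma_{n-1}$. On the sphere $\sigma_n^2=(\sigma_1\cdots\sigma_{n-2})^{n-1}$, so the length grows by a factor $O(n^2)$. The resulting braid conjugates $h_1$ to $h_2$ up to a central factor, which is trivial because the exponent sums agree.

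Such a conjugator is a certificate, since the word problem is solvable in time polynomial in $n$ and the length \cite[Chapter 9]{ECH}.
\end{proof}

\subsection{The lower bounds}
Here $S$ is fixed while a parameter $n$ tends to infinity, and $C_S$ denotes constants independent of $n$. We use the fact that the centralizer of a pseudo-Anosov element is virtually cyclic \cite{McC}.

\begin{theorem}[Lower Bounds]\label{lower}
We have $K(S)\ge\Lambda(g)/C$, and $K_{pA}(S)\ge g/C$ when $g\ge4$.
\end{theorem}

\begin{proof}[Proof of the first bound]
Two noncommuting generators show that $K(S)\ge1/4$, so assume $g\ge6$. Let $\pi$ be a permutation without fixed points of $b\le g-4$ letters, of order $N=\Lambda(g-4)$. By \eqref{landau}, $N\ge\Lambda(g)/C$.

\bfheading{The planar maps.} Let $P$ be a sphere with punctures $y_1,\dots,y_4$ and $v_1,\dots,v_b$. Let $\mathcal G\subset\Mod(P)$ be the subgroup fixing $y_4$ and preserving $\{y_1,y_2,y_3\}$. Forgetting the $v_i$ gives a homomorphism $u\mapsto\bar u$ from $\mathcal G$ to $PSL_2(\Z)$.

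Let $\alpha$ cut off a four-holed sphere $Z$ containing $y_1,y_2,y_3$. Choose curves $a,a'\subset Z$ crossing twice so that $x=T_aT_{a'}^{-1}$ has image $U^2V^2$, where $U$ and $V$ are the two positive elementary matrices.

Choose $\phi\in\mathcal G$ which permutes the $v_i$ by $\pi$ and has $\bar\phi=U^2$. We may assume that $\alpha$ and $\phi\alpha$ are as far apart as we like in the curve complex $\CC(P)$. To arrange this, multiply $\phi$ by a high power of a pseudo-Anosov push of $v_1$ \cite[Theorem 14.6]{FM}. Put $f_n=\phi x^n$.

As $n\to\infty$, the projections to $Z$ of $f_n^{-1}\alpha=x^{-n}\phi^{-1}\alpha$ and of $f_n\alpha=\phi\alpha$ diverge. By the Bounded Geodesic Image Theorem \cite[Theorem 3.1]{MM2}, a geodesic between these curves then passes within 1 of $\alpha$. Since $\CC(P)$ is hyperbolic \cite{MM1}, the orbit of $\alpha$ is a quasi-geodesic. So $f_n$ is pseudo-Anosov for large $n$.

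Hyperbolic conjugacy classes in $PSL_2(\Z)$ correspond to cyclic positive words in $U,V$. The cyclic word $\bar f_n=U^2(U^2V^2)^n$ has exactly one block $U^4$. So $\bar f_n$ generates its own centralizer, and it is not conjugate to $\bar f_{n+1}$.

The centralizer of $f_n$ in $\mathcal G$ is virtually cyclic, so its map to $PSL_2(\Z)$ has finite kernel. This kernel is trivial, because a periodic map of a sphere fixing four punctures is the identity. Thus the centralizer is $\langle f_n\rangle$.

\bfheading{The conjugate pair.} Take two copies $Y_1,Y_2$ of $P$, and glue corresponding holes other than $y_4$. Join the two copies of $y_4$ by a surface with two boundary components, genus $g-b-3\ge1$, and $p$ punctures. The result is $S$.

Let $\Phi\in\Mod(S)$ induce $\phi$ on both $Y_i$ and the identity on the third piece. Let $x_i$ be the copy of $x$ in $Y_i$. With $j=\lfloor N/2\rfloor$, put
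$$h_1=\Phi\,x_1^n\,x_2^{n+1},\qquad h_2=\Phi\,(\Phi^{-j}x_1^n\Phi^j)\,x_2^{n+1},\qquad w_0=\Phi^{-j}(\Phi x_1^n)^j .$$
The element $w_0$ is a product of conjugates of $x_1^n$ by powers of $\Phi$. It is therefore supported in $Y_1$ and commutes with $x_2$. It follows that $w_0h_1w_0^{-1}=h_2$.

Each $x_i$ is supported in a four-holed sphere with connected complement. So it is conjugate to a fixed element of the first three handles, whose length is absolutely bounded. Hence
\begin{equation}\label{short}
|h_1|+|h_2|\le Cn+C_S .
\end{equation}

\bfheading{The conjugators.} Any conjugator is $w=w_0z$ with $z$ commuting with $h_1$. Such a $z$ permutes the pseudo-Anosov pieces $Y_1,Y_2$ and preserves the third piece. It also preserves $\{y_1,y_2,y_3\}$, since these are the curves between $Y_1$ and $Y_2$ fixed by $h_1$. It cannot exchange the $Y_i$, as $\bar f_n$ and $\bar f_{n+1}$ are not conjugate.

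So $z$ restricts to $f_n^k$ and $f_{n+1}^{k'}$. The two induced permutations of the $v_i$ must agree, so $k\equiv k' \bmod N$. Thus $w$ restricts to $\phi^{-j}f_n^{j+k}$ and $f_{n+1}^{k'}$, and $|j+k|+|k'|\ge j$.

The matrix $U^2V^2$ has an entry 5. By positivity, the image in $PSL_2(\Z)$ of one of the two restrictions has an entry at least $5^{nj/2}/C_S$ in absolute value. Forgetting punctures does not increase intersection numbers. So $i(w\beta,\beta')\ge5^{nj/2}/C_S$ for some $\beta,\beta'$ among the copies of $a,a'$.

On the other hand, each standard generator multiplies word lengths in $\pi_1(S)$ by at most an absolute constant. So $i(w\beta,\beta')\le C_SC^{|w|}$. Hence $|w|\ge Nn/C-C_S$. Compare with \eqref{short} and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of the second bound]
Let $H_1,\dots,H_g$ be the handles, as one-holed tori. Let $\omega$ permute them cyclically and preserve the standard basis of the homology of $\bar S$, the surface with its punctures filled in. Put $m=g-2$ and $W=S\setminus(H_1\cup\dots\cup H_m)$. Let $\psi$ be a pseudo-Anosov map of $W$ which is a product of twists about curves bounding one-holed tori \cite[Theorem 14.1]{FM}. Put $h=\omega\psi^k$. It acts with finite order on the homology of $\bar S$, and $hH_i=H_{i+1}$ for $i\le m$.

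We check that $h$ is pseudo-Anosov for large $k$. Consecutive domains $W_i=h^iW$ overlap, and $d_{W_i}(\partial W_{i-1},\partial W_{i+1})$ is as large as we like. Suppose $\gamma$ is a periodic curve. A curve missing $W$ is carried into $H_{m+1}$ by a power of $h$, so we may assume that $\gamma$ cuts $W_0$. Its projection there is far from one of $\partial W_{\pm1}$, say $\partial W_1$.

Behrstock's inequality for subsurfaces \cite[Theorem 4.3]{Beh} shows inductively that $\gamma$ projects near $\partial W_{i-1}$ in $\CC(W_i)$ for all $i\ge1$. By periodicity this holds for all $i$. The same induction, run backwards, shows that the $W_i$ are distinct and that $\partial W_1$ projects near $\partial W_{i+1}$ in $\CC(W_i)$ for all $i\le0$. So $\gamma$ and $\partial W_1$ have large projection distance in infinitely many domains, contrary to \cite[Lemma 6.2]{MM2}.

Now let $x=T_{m_1}T_{a_1}^{-1}$, which is supported in $H_1$. For $0\le i\le m$ the element $x_i=h^ixh^{-i}$ is supported in $H_{i+1}$. With $w_0=x_0^n\cdots x_{m-1}^n$ we have
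$$h'=w_0hw_0^{-1}=x_0^nx_m^{-n}h,\qquad|h|+|h'|\le Cn+C_S .$$
The centralizer of $h$ contains $\langle h\rangle$ with finite index, so it acts on homology through a finite group. The element $w_0$ has $m$ eigenvalues greater than $2^n$. Hence every conjugator $w$ from $h$ to $h'$ has norm at least $2^{mn}/C_S$ on $\bigwedge^mH_1(\bar S;\R)$.

A standard generator acts by a bounded matrix on the span of at most four basis vectors, and fixes the others. So its norm on this exterior power is at most $C$. Thus $|w|\ge mn/C-C_S$, and we let $n\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} C. Abbott and J. Behrstock, \emph{Conjugator lengths in hierarchically hyperbolic groups}, Groups Geom. Dyn. 17 (2023).

\bibitem{AHT} I. Agol, J. Hass and W. Thurston, \emph{The computational complexity of knot genus and spanning area}, Trans. Amer. Math. Soc. 358 (2006).

\bibitem{Bar} F. Baroni, \emph{Uniformly polynomial-time classification of surface homeomorphisms}, arXiv:2402.00231.

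\bibitem{Beh} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).

\bibitem{BD} J. Behrstock and C. Dru\c tu, \emph{Divergence, thick groups, and short conjugators}, Illinois J. Math. 58 (2014).

\bibitem{Bel} M. Bell, \emph{Deciding reducibility of mapping classes is in NP}, preprint, 2014.

\bibitem{Bir} J. Birman, \emph{Braids, links, and mapping class groups}, Ann. of Math. Studies 82, 1974.

\bibitem{BLM} J. Birman, A. Lubotzky and J. McCarthy, \emph{Abelian and solvable subgroups of the mapping class group}, Duke Math. J. 50 (1983).

\bibitem{BRS} M. Bridson, T. Riley and A. Sale, \emph{Conjugator length in finitely presented groups}, arXiv:2607.20401.

\bibitem{Cal} M. Calvez, \emph{Fast Nielsen--Thurston classification of braids}, Algebr. Geom. Topol. 14 (2014).

\bibitem{DW} I. Dynnikov and B. Wiest, \emph{On the complexity of braids}, J. Eur. Math. Soc. 9 (2007).

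\bibitem{ECH} D. Epstein, J. Cannon, D. Holt, S. Levy, M. Paterson and W. Thurston, \emph{Word processing in groups}, Jones and Bartlett, 1992.

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{HT} A. Hatcher and W. Thurston, \emph{A presentation for the mapping class group of a closed orientable surface}, Topology 19 (1980).

\bibitem{LY} M. Lackenby and M. Yazdi, \emph{Bounds for the number of moves between pants decompositions, and between triangulations}, arXiv:2401.14233.

\bibitem{Man} J. Mangahas, \emph{A recipe for short-word pseudo-Anosovs}, Amer. J. Math. 135 (2013).

\bibitem{MM1} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. 138 (1999).

\bibitem{MM2} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. 10 (2000).

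\bibitem{MSTW} J. Matou\v sek, E. Sedgwick, M. Tancer and U. Wagner, \emph{Untangling two systems of noncrossing curves}, Israel J. Math. 212 (2016).

\bibitem{McC} J. McCarthy, \emph{Normalizers and centralizers of pseudo-Anosov mapping classes}, preprint, 1994.

\bibitem{MT} Y. Minsky and S. Taylor, \emph{Fibered faces, veering triangulations, and the arc complex}, Geom. Funct. Anal. 27 (2017).

\bibitem{Nic} J.-L. Nicolas, \emph{On Landau's function $g(n)$}, arXiv:1312.2569.

\bibitem{Pen} R. Penner, \emph{Bounds on least dilatations}, Proc. Amer. Math. Soc. 113 (1991).

\bibitem{Raf} K. Rafi, \emph{A combinatorial model for the Teichm\"uller metric}, Geom. Funct. Anal. 17 (2007).

\bibitem{Rau} G. Rauzy, \emph{\'Echanges d'intervalles et transformations induites}, Acta Arith. 34 (1979).

\bibitem{SW} S. Schleimer and B. Wiest, \emph{Garside theory and subsurfaces: some examples in braid groups}, arXiv:1807.01500.

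\bibitem{Tao} J. Tao, \emph{Linearly bounded conjugator property for mapping class groups}, Geom. Funct. Anal. 23 (2013).

\end{thebibliography}

\end{document}
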